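\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\RGc}{R\Gamma_{\mathrm{c}}}

\begin{document}

\title{Geometric realization of the local Langlands correspondence
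for simple supercuspidal representations of split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext{2020 \textit{Mathematics Subject Classification}.
Primary: 11S37; Secondary: 22E50, 14G45.}

\begin{abstract}
For a split simple adjoint group over any non-archimedean local field,
we compute the contribution of a simple supercuspidal representation
to the cohomology of the moduli spaces of local shtukas
by a local geometric method.
The Weil group acts through the wild local monodromy of a Kloosterman sheaf.
As a consequence, the Fargues--Scholze parameter is a simple wild parameter,
as Gross and Reeder predicted, in every residue characteristic.
\end{abstract}

\section{Introduction}
Let $K$ be a non-archimedean local field of residue characteristic $p$,
and let $W_K$ be its Weil group.
In \cite{IT12}, Imai and Tsushima use local geometry to determine
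the part of the cohomology of the Lubin--Tate curves that belongs to
a supercuspidal representation of conductor three.
Their main case is $p=2$, where the representation of $W_K$ is primitive.

These are the simple supercuspidal representations of $\mathit{GL}_2(K)$.
Gross and Reeder \cite{GR10} construct such representations for
split simple groups of all types.
They predict that the Langlands parameter is \emph{simple wild}:
its adjoint representation has no inertia invariants,
and the Swan conductor of this representation is the rank of the group.
The analogue of the dyadic case is the case where
$p$ divides the Coxeter number $h$.
The depth $1/h$ is then out of reach of constructions based on tame tori.

We extend the realization theorem \cite[Theorem 5.3]{IT12}
to every split simple adjoint group $G$, every $K$,
and every irreducible representation $V$ of the dual group $\widehat{G}$.
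The Lubin--Tate curves are replaced by the moduli spaces of local shtukas
attached to $V$, whose cohomology is expressed by the Hecke operator $T_V$
of \cite{FS}.
For a simple supercuspidal representation $\pi$ of $G(K)$
with Fargues--Scholze parameter $\phi_{\pi}$, we prove
\[
 T_V(\pi)\simeq \pi'\otimes M_V,\qquad
 M_V^{\mathrm{ss}}\simeq V\circ\phi_{\pi}
 \simeq(\Kl_{V,K}\otimes\eta)^{\mathrm{ss}}.
\]
Here $\pi'$ is an explicit simple supercuspidal representation of
an inner form of $G$, and $\eta$ is an explicit unramified character.
The representation $\Kl_{V,K}$ is the monodromy at the wild point of
the Kloosterman sheaf of Heinloth, Ng\^o and Yun \cite{HNY13},
transferred to $K$ as in \cite{Del84}.
See Theorem \ref{main} for the precise statement.
It includes all the basic local Shimura varieties of $G$,
among them those of types $E_6$ and $E_7$.
It also gives the prediction of Gross and Reeder for $\phi_\pi$
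with no condition on $p$, for example for $E_8$ over
$\mathbb{Q}_2$, $\mathbb{Q}_3$ and $\mathbb{Q}_5$ (Corollary \ref{GR}).

Let us compare this with earlier work.
For $\mathit{GL}_n$, the parameters are studied in \cite{BH14} and \cite{IT15},
and they are realized on affinoids in \cite{IT20}, \cite{IT21} and \cite{Mie16}.
Orthogonal groups over dyadic fields are treated in \cite{AHKO}
through the endoscopic classification.
For general groups and large $p$, simple wild packets are constructed in
\cite{Kal13}.
Cotner and Feng \cite{CF26} study the Fargues--Scholze parameters of
Yu's tame supercuspidal representations.
If $K$ has characteristic $p$, then $\phi_\pi$ can be found by
a global argument from \cite{HNY13}, \cite{GL17} and \cite{LH23}.
The close fields theorem of \cite{LH24} carries such information only to
$p$-adic fields of sufficiently large absolute ramification.
Our argument applies to every $K$.
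It does not globalize $K$ or $\pi$, and uses no Shimura variety.
The realization needs from \cite{HNY13} only the properties of
exponential sums recalled in Section \ref{secKl}.

There are two things that we do not prove.
We determine $V\circ\phi_\pi$ for all $V$, but in general this is weaker
than determining $\phi_\pi$ up to $\widehat{G}$-conjugacy.
Also, the local Langlands correspondence here is that of \cite{FS},
and we do not repeat the comparison of epsilon factors
made for $\mathit{GL}_2$ in \cite[Section 6]{IT12}.

The paper is arranged as follows.
Section \ref{secHk} introduces the representations and the Hecke operators.
In Section \ref{secKl}, we locate the critical points of
the Kloosterman function on a Bott--Samelson variety,
adapting the root subgroup argument of \cite{HNY13}.
In Section \ref{secTube}, we construct an open subspace of the shtuka space
and show that it has the cohomology of a tube in characteristic $p$.
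Following an idea of Deligne, we compare the two spaces modulo a uniformizer.
This precision is enough because $1/h<1$.
In Section \ref{secReal}, we show that this subspace generates $T_V(\pi)$.
In Section \ref{secLLC}, a growth estimate for symmetric groups
gives the opposite bound and identifies the parameter.

\subsection*{Notation}
Let $k$ be the residue field of $K$, $q=|k|$, and $\varpi$ a uniformizer.
Let $C$ be a completed algebraic closure of $K$, with residue field
$k^{\mathrm{ac}}$ and tilt $F$.
We choose $z\in F$ with $z^{\sharp}=\varpi$,
together with compatible rational powers.
The valuation $v$ of $F$ is normalized by $v(z)=1$.
For a perfect $k$-algebra $R$, let $W(R)$ be the ring of
$\cO_K$-Witt vectors, with Frobenius $\varphi$ and Teichm\"uller map $[\,\cdot\,]$.
We fix a prime $\ell\neq p$, a square root of $q$ in $\Ql$ and
a non-trivial character $\psi\colon k\to\Ql^{\times}$.
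For a function $f$, let $\cL_\psi(f)$ be the sheaf associated to $\psi$
and the $k$-torsor $w^q-w=f$.
The $\ell$-adic cohomology of a quasi-compact space is obtained
from torsion coefficients by passing to the limit.

The group $G$ is taken over $\mathbb{Z}$, with a pinning $T\subset B$.
We write $n$ for its rank, $\mathfrak g$ for its Lie algebra,
and $\rho^{\vee}$ for the half sum of the positive coroots.

\section{Representations and Hecke operators}\label{secHk}

\subsubsection*{Definition of $I$, $E$, $\lambda$ and $\Omega$}
Let $u$ be a variable.
For an affine root $a=\alpha+m$, we put
$U_a(c)=U_{\alpha}(cu^m)$ and $\deg a=mh+\mathrm{ht}\,\alpha$.
We give $u^m\Lie T$ the degree $mh$.
The simple affine roots $\alpha_0,\dots,\alpha_n$ are those of degree one,
and $\alpha_0$ is the one with $m=1$.
Let $I\subset G[[u]]$ be the inverse image of $B$, and let $I^+$ and $I^{++}$
be its filtration subgroups of degrees $\geq1$ and $\geq2$.
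Let $I^-\subset G[[u^{-1}]]$ be the subgroup of degree $\leq-1$.
We have
\[
 I/I^{++}=T\ltimes E,\qquad E=\prod_{i=0}^n U_{\alpha_i}\simeq\mathbb{G}_a^{n+1}.
\]
Let $\lambda\colon E\to\mathbb{G}_a$ be the sum of the coordinates.
Its stabilizer in $T$ is trivial.

Each element of length zero in the extended affine Weyl group
has a unique lift to $N_G(T)(\mathbb{Z}[u^{\pm1}])$ that preserves $\lambda$.
Indeed, a lift permutes the coordinates of $E$ up to sign.
We can correct $n$ of the signs by $T(\mathbb{Z})$.
The last one is then correct, because an invariant polynomial of degree $h$
on $\mathfrak g_{\mathbb{Q}}$ detects the $\alpha_0$-coordinate.
These lifts form a finite abelian group $\Omega\simeq\pi_1(G)$,
which normalizes $I$ and $I^-$.

We define $I(W(R))$, its subgroups, and $\Omega\subset G(K)$
in the same way, with $\varpi$ in place of $u$.

\subsubsection*{Definition of $J_b$ and $\pi_{b,\omega}$}
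For $b\in\Omega$, we put $\varphi_b=\Ad(b)\circ\varphi$.
Let $J_b$, $I_b$, $I_b^+$, $I_b^{++}$ and $T_b$ be the groups of
$\varphi_b$-fixed points in $G(W(k^{\mathrm{ac}})[1/\varpi])$,
in its subgroups $I$, $I^+$, $I^{++}$, and in $T(k^{\mathrm{ac}})$.
Then $J_1=G(K)$, and $J_b$ is the group of points of an inner form of $G$.
It contains $\Omega$.
For a character $\omega$ of $\Omega$, we put
\[
 \pi_{b,\omega}=\cInd_{\Omega\ltimes I_b^+}^{J_b}
 \bigl(\omega\otimes(\psi\circ\lambda)\bigr).
\]
This representation is irreducible and supercuspidal
(\cite[\S9]{GR10}, \cite[Proposition 2.4]{RY14}).
Every simple supercuspidal representation of $G(K)$ is
$\pi_{1,\omega}$ for some choice of $\varpi$ and $\omega$.

\subsubsection*{Definition of $T_V$ and $\phi_\pi$}
We put $\xi=u-1$ and $\Gr=G((\xi))/G[[\xi]]$.
Let $\Gr^{\dR}$ be the $B_{\dR}^+$-Grassmannian over $C$.
For a representation $V$ of $\widehat G$, let $\cS_V$ be the Satake sheaf
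on $\Gr_k$ or $\Gr^{\dR}$, normalized to have weight zero.

The Frobenius $b\varphi$ defines a basic $G$-bundle $\cE_b$ on the
Fargues--Fontaine curve, with automorphism group $J_b$.
We regard a smooth representation of $J_b$ as a sheaf on $\Bun_G$
by extension by zero.
The modifications of a bundle $\cE$ are parametrized by $\Gr^{\dR}$.
The stalk of $T_V(\mathcal F)$ at $\cE$ is the cohomology of $\Gr^{\dR}$
with coefficients in the tensor product of $\cS_V$ and the pullback of
$\mathcal F$.
Thus the stalk of $T_V(\pi)$ at $\cE_b$ is the $\pi$-part of the cohomology of
a moduli space of local shtukas (\cite[IX.3]{FS}).
The opposite orientation of the modifications would change the parameters
by the Chevalley involution.

By \cite[IX.2]{FS}, the group $W_K^m$ acts on
$T_{V_1}\cdots T_{V_m}\simeq T_{V_1\otimes\dots\otimes V_m}$,
compatibly with permutations.
Let $\pi$ be irreducible.
Its semisimple parameter $\phi_\pi$ is characterized as follows
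(\cite[IX.4]{FS}).
For $\widehat G$-maps $1\to V_1\otimes\dots\otimes V_m\to1$ and
$(\sigma_i)\in W_K^m$, the composite
\begin{equation}\label{exc}
 \pi\longrightarrow T_{V_1\otimes\dots\otimes V_m}(\pi)
 \xrightarrow{(\sigma_i)}T_{V_1\otimes\dots\otimes V_m}(\pi)\longrightarrow\pi
\end{equation}
is the corresponding matrix coefficient of $\bigotimes_i\phi_\pi(\sigma_i)$.

\subsubsection*{Definition of $Y$ and $T_Y$}
Let $\mathsf B\subset G[[\xi]]$ be the standard Iwahori subgroup.
Take parahoric subgroups $P_1,\dots,P_m$ containing $\mathsf B$, with
$P_1=G[[\xi]]$, and an element $\nu\in N_G(T)(\mathbb{Z}[\xi^{\pm1}])$
normalizing $\mathsf B$.
By a \emph{Bott--Samelson variety}, we mean
\[
 Y=P_1\times^{\mathsf B}\dots\times^{\mathsf B}P_m/\mathsf B,\qquad
 \mathrm{m}\colon Y\to\Gr;\ (p_i)\mapsto p_1\cdots p_m\nu .
\]
This is an iterated bundle of flag varieties over $\mathbb{Z}$,
and $\mathrm m$ is $G[[\xi]]$-equivariant.
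The convolution $Y_1*Y_2$ of two such varieties is again one.

The parahoric subgroups come from smooth group schemes over $\mathbb{Z}[\xi]$.
Hence the same formula defines $Y\langle\Lambda\rangle$ for a
$\xi$-adically complete ring $\Lambda$ without $\xi$-torsion,
the quotients being sheafified.
We have $Y\langle R[[\xi]]\rangle=Y(R)$.
The diamond $Y^{\dR}=Y\langle B_{\dR}^+\rangle$ is proper and
cohomologically smooth (\cite[VI.5]{FS}).
We put $\cK_Y=R\mathrm m_*\Ql$, and write $T_Y$ for the Hecke operator
with kernel $\cK_Y$.

\begin{lem}\label{dec}
There are representations $V_j$ of $\widehat G$ with the following
properties on both $\Gr_k$ and $\Gr^{\dR}$.
Geometrically we have $\cK_Y\simeq\bigoplus_j\cS_{V_j}[-j]$.
With its Weil structure, ${}^pH^j(\cK_Y)$ has the semisimplification
$\cS_{V_j}(-j/2)$.
Moreover, each irreducible $V$ occurs for some $Y$ for which
all the other constituents have smaller highest weights.
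\end{lem}
\begin{proof}
The splitting is the decomposition theorem.
On $\Gr^{\dR}$, we apply it after passing to the Witt vector Grassmannian
by \cite[Corollary VI.6.7]{FS}.
The semisimplifications of the perverse cohomology sheaves are determined by
the constant term of $\cK_Y$.
The torus $T$ has finitely many fixed points on $Y$.
Their attracting sets are iterated bundles of affine spaces,
whose dimensions depend only on the root datum.
So the constant term is the same sum of Tate twists in the two cases,
with $\Ql(-i)$ in degree $2i$.
For the last claim, we take $Y$ whose image is the support of $\cS_V$.
\end{proof}

We put $V_Y=\bigoplus_jV_j$.

\section{Cohomology of Kloosterman variety}\label{secKl}

\subsubsection*{Definition of $\Gr^\circ$, $A$, $\theta$ and $f$}
For a ring $R$, consider the group of $A^+\in G(R[u,\xi^{-1}])$
whose expansion at $u=0$ lies in $I^+$
and whose expansion at $u=\infty$ lies in $I^-\Omega T$.
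By the Birkhoff decomposition, $A^+\mapsto A^+G[[\xi]]$ identifies this group
with an open subspace $\Gr^\circ\subset\Gr$ (cf.\ \cite{HNY13}).
At $u=\infty$, we write $A^+=A^-e\theta^{-1}$ with
$A^-\in I^-$, $e\in\Omega$ and $\theta\in T$. We put
\[
 A=A^+\theta=A^-e.
\]
The element $e$ labels the connected components of $\Gr$.
Let $f_0,\dots,f_n$ be the coordinates of the image of $A^+$ in $E$.
Then $f=\sum_if_i$ is a homomorphism $\Gr^\circ\to\mathbb{G}_a$.
For $t\in T$, we have
\begin{equation}\label{torus}
 A^{\pm}(ty)=\Ad(t)A^{\pm}(y),\qquad
 \theta(ty)=t\,\theta(y)\,(e^{-1}te)^{-1}.
\end{equation}

\subsubsection*{Definition of $\Kl_V$ and $\kappa_e$}
For $x\in\mathbb{G}_m$, we put $f^{x}=x^{-1}f_0+f_1+\dots+f_n$.
Let $\Kl_V$ be the direct image with compact supports of
$\cS_V\otimes\cL_\psi(f^x)$ under
$\Gr_k^\circ\times\mathbb{G}_{m}\to\mathbb{G}_{m,k}$.
We use the following facts from \cite[Theorem 1 and \S4]{HNY13}.
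The complex $\Kl_V$ is a local system of rank $\dim V$ in degree zero.
The functor $V\mapsto\Kl_V$ is a tensor functor,
with tensor structure induced by the multiplication of $\Gr^\circ$.
The resulting $\widehat G$-local system is tame at $x=\infty$,
with regular unipotent monodromy.

Substituting $xu$ for $u$, we embed $\Omega$ in $G[[\xi]]$.
Translation by this group preserves $\Gr^\circ$, its multiplication, and $f^x$.
Hence $\Omega$ acts on $\Kl$ by tensor automorphisms.
An element of finite order of $\widehat G$ that commutes with a
regular unipotent element is central.
Therefore, if $\cS_V$ is supported on the component $e$, then $\Omega$ acts on
$\Kl_V$ by a character $\kappa_e$ that depends only on $e$.
We have $\kappa_1=1$.

\subsubsection*{Definition of $\Delta$ and $\Kl_{V,K}$}
For $\sigma\in W_K$, we have $(\sigma(z)/z)^\sharp=1$,
and so $\sigma(z)/z\equiv1 \bmod z$.
Hence the disc $\Delta=\{v(x-z)\geq2\}$ over $F$ is stable under $W_K$.
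We will see that $\Kl_V$ is constant on $\Delta$. We put
\[
 \Kl_{V,K}=H^0(\Delta,\Kl_V).
\]
Constancy on $\Delta$ means that the slopes at $x=0$ are less than one.
In that case, $\Kl_{V,K}$ is the transfer of the local monodromy at $x=0$
by the isomorphism
\begin{equation}\label{Del}
 W_K/I_K^{1}\simeq W_{k((z))}/I_{k((z))}^{1}
\end{equation}
of \cite{Del84}, where $I^1$ denotes the ramification group in the upper numbering.
This is the description of \eqref{Del} by connected components of
tubular neighbourhoods (cf.\ \cite{Hat14}).
The isomorphism \eqref{Del} preserves the ramification filtrations.

\medskip
For a Bott--Samelson variety $Y$, we put $Y^\circ=\mathrm m^{-1}(\Gr^\circ)$.
If $Y=Y_1*Y_2$, let $Y^{\circ\circ}\subset Y^\circ$ be the open subset
lying over $Y_1^\circ$.

\begin{lem}\label{crit}
The critical locus of $f$ on $Y_k^\circ$ is proper.
If $Y=Y_1*Y_2$, it is contained in $Y^{\circ\circ}$.
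\end{lem}
\begin{proof}
Let $y$ be a geometric point of $\Gr\setminus\Gr^\circ$.
By the Birkhoff decomposition, $y$ has a representative
$g\in G[u,\xi^{-1}]$ that lies in $I$ at $0$ and in $I^-\tilde w$ at $\infty$,
where $\tilde w$ has positive length.
We take a simple affine root $a$ with $\tilde w(a)<0$, and put
$\gamma_c=gU_a(c)g^{-1}$.
Then $\gamma_c$ lies in $I^+$ at $0$ and in $I^-$ at $\infty$,
and $f(\gamma_c)$ is a non-zero multiple of $c$.

Suppose that $y$ is the image of a point $y_1\in Y_1$.
Then $\gamma_c$ acts on the fiber of $(Y_1*Y_2)^\circ$ over $y_1$,
and translates $f$ by $f(\gamma_c)$.
So this fiber contains no critical point. This proves the second claim.

Let $\beta\in\mathfrak g^*[u^{-1}]$ be the element of degree $-1$ such that
$\Res_0\langle\beta,\cdot\rangle\,du/u$ restricts to $\lambda$ on $\Lie I^+$.
We consider the closed subset
\[
 Z=\{gG[[\xi]]\mid \Ad(g^{-1})\beta\in\mathfrak g^*[[\xi]]\}\subset\Gr .
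\]
If the above $y$ were in $Z$, the form
$\langle\beta,d\gamma_c/dc|_{c=0}\rangle\,du/u$
would be regular on $\mathbb{G}_m$.
Its residue would be non-zero at $0$ and zero at $\infty$, which is impossible.
Hence $Z\subset\Gr^\circ$,
and it suffices to show that critical points map to $Z$.

We identify the tangent space of $\Gr$ at $A^+$ with
$\mathfrak g((\xi))/\mathfrak g[[\xi]]$ by left translation.
By the residue theorem, $df$ is $-\Res_1\langle\beta,\cdot\rangle\,du/u$.
At the image of a critical point, $df$ vanishes on
$\Ad(A^+)^{-1}\mathfrak g[[\xi]]$.
So $\Ad(A^+)\beta-\beta$ is regular at $u=1$, and is a Laurent polynomial.
Its expansion at $0$ has only terms of degree $\geq0$,
and its expansion at $\infty$ has only terms of degree $\leq-1$.
Thus $\Ad(A^+)\beta=\beta$, and the point lies in $Z$.
\end{proof}

\subsubsection*{Definition of $\bT_Y$ and $N_Y$}
Let $\bT_Y$ be the generic fiber of the formal completion of $Y^\circ_{\cO_F}$.
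We put
\[
 N_Y=\RGc\bigl(\bT_Y,\cL_\psi(z^{-1/h}f)\bigr).
\]
We embed $\bT_Y$ in $Y^\circ_F$ through translation by $\rho^\vee(z^{-1/h})$.
The image is stable under $W_K$, and $f^z$ pulls back to $z^{-1/h}f$.
For $x\in\Delta$, the function $f^x-f^z$ has valuation at least $1-1/h>0$ on $\bT_Y$.
The map $w\mapsto w^q-w$ is bijective on topologically nilpotent functions.
So $\cL_\psi(f^x)|_{\bT_Y}$ is canonically independent of $x\in\Delta$.
This gives an action of $W_K$ on $N_Y$.
It also gives an equivariant map from the constant complex $N_Y$ on $\Delta$
to the complex with stalks $\RGc(Y^\circ_F,\cL_\psi(f^x))$.
At $x=z$, this map is
\begin{equation}\label{toKl}
 N_Y\longrightarrow\RGc\bigl(Y^\circ_F,\cL_\psi(f^z)\bigr)
 \simeq\bigoplus_j(\Kl_{V_j})_z[-j].
\end{equation}

\begin{prop}\label{tubep}
The map \eqref{toKl} is injective on cohomology.
In particular, $\dim H^*(N_Y)\leq\dim V_Y$, and $\Omega$ acts on $H^*(N_Y)$
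by $\kappa_e$.
If $Y=Y_1*Y_2$, then $N_Y$ does not change when we replace $\bT_Y$ by
the tube of $Y^{\circ\circ}$.
The latter claim holds also on any finite \'etale cover of $Y^\circ_k$.
\end{prop}
\begin{proof}
Let $\Psi$ be the complex of nearby cycles of $\cL_\psi(z^{-1/h}f)$.
By \cite[Theorems 3.5.13 and 5.7.8]{Hub96},
the tube of an open subset $O$ has cohomology $R\Gamma(O,\Psi)$ and
compactly supported cohomology $\RGc(O,\Psi)$.
On the affine line with coordinate $c$,
the nearby cycles of $\cL_\psi(z^{-1/h}c)$ vanish (\cite[1.3.1.2]{Lau87}).
So $\Psi$ vanishes wherever $f$ is smooth.
Now Lemma \ref{crit} gives the claims on $Y^{\circ\circ}$.
It also shows that $\RGc\to R\Gamma$ is an isomorphism for $\bT_Y$.
This isomorphism factors through \eqref{toKl}.
\end{proof}

\section{Reduction of a tube in the shtuka space}\label{secTube}
Let $(R,R^+)$ be an affinoid perfectoid algebra over $F$,
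with spectral valuation $v$.
All existence statements in this section are local for the v-topology.

\subsubsection*{Definition of $G_r^{>s}$ and $\mathbb{I}_r$}
For $r>0$, we put
$v_r(\sum[c_m]\varpi^m)=\inf_m(rv(c_m)+m)$ on $W(R^+)[1/\varpi,1/[z]]$.
Let $B_r$ be the completion, and let $B_{[r,r']}$ be the completion for
$\min(v_r,v_{r'})$. We have $v_r\circ\varphi=v_{qr}$.

We adjoin $\varpi^{1/h}$ to $B_r$. For $s\geq0$, let $G_r^{>s}$ be the group of
$g\in G(B_r)$ such that $\Ad(\rho^\vee(\varpi^{1/h}))g$ is integral and is
congruent to $1$ modulo the elements with $v_r>s$.
We define $G_r^{\geq s}$ for $s>0$ similarly.
For $a=\alpha+m$, the element $U_\alpha(c\varpi^m)$ lies in $G_r^{>s}$
if and only if $v_r(c)+(\deg a)/h>s$.
These groups are normalized by $\Omega$ and by
\[
 \mathbb{I}_r=[T(R^+)]\,G_r^{>0},
\]
and we have $[G_r^{>0},G_r^{\geq s}]\subset G_r^{>s}$.
The intersections of $J_b$ with $\mathbb{I}_r$, $G_r^{>0}$ and $G_r^{>1/h}$
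are $I_b$, $I_b^+$ and $I_b^{++}$.
We fix a rational number $r_0$ with $1/q<r_0<1$.

\begin{lem}\label{Lang}
For $M\in G_{r_0}^{>1/h}$, the equation $\varphi_b(x)=Mx$ has a solution
$x\in G(B_{[r_0,qr_0]})$ that lies in $G_r^{>1/h}$ for all $r\in[r_0,qr_0]$.
\end{lem}
\begin{proof}
First, let $c'\in B_{r_0}$.
We claim that $\varphi(x)-x=c'$ has a solution with
$v_r(x)\geq v_{r_0}(c')$ for all $r\in[r_0,qr_0]$.
Writing $c'$ as a convergent sum, we may assume that $c'=[c]\varpi^m$.
If $v(c)>0$, we take $x=-\sum_{i\geq0}[c^{q^i}]\varpi^m$.
If $v(c)\leq0$, we solve the equation in $\varpi^mW(R)$
one coefficient at a time.
All the coefficients have valuation at least $v(c)/q$, which proves the claim.

The Lie algebra has a $\varphi_b$-fixed basis adapted to the filtration by degree.
Further, $G_r^{\geq s}/G_r^{\geq2s}$ is the corresponding quotient of
the Lie algebra.
So for $M\in G_{r_0}^{\geq s}$, the claim gives $x_1$ that lies in
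$G_r^{\geq s}$ for all $r\in[r_0,qr_0]$ and satisfies
$\varphi_b(x_1)^{-1}Mx_1\in G_{r_0}^{\geq2s}$.
We iterate and take the product.
\end{proof}

\subsubsection*{Definition of $\mathrm{red}$ and $\bU_Y$}
We evaluate the variable $u$ at $\varpi/[z]$.
Then $\xi$ generates the kernel of $B_{\dR}^+\to R^\sharp$.
The ring
\[
 \Lambda=W(R^+)[[\xi]]/([z]u-\varpi)\subset B_{\dR}^+
\]
satisfies $\Lambda/\xi=R^{\sharp+}$ and $\Lambda/[z]=(R^+/z)[[\xi]]$.
Since flag varieties are proper, $Y\langle\Lambda\rangle\to Y^{\dR}$
is an isomorphism of sheaves.
We put $d=\rho^\vee([z^{1/h}])$, and define
\[
 \mathrm{red}\colon Y^{\dR}\to Y(\cO^+/z);\ y\mapsto dy \bmod [z].
\]
Let $\bU_Y$ be the inverse image of $Y^\circ(\cO^+/z)$.
It is a quasi-compact open subspace of $Y^{\dR}$.
We put $\iota=\Ad(d^{-1})$. For $a=\alpha+m$, we have
\begin{equation}\label{iota}
 \iota(U_\alpha(cu^m))=U_\alpha\bigl(c[z]^{-(\deg a)/h}\varpi^m\bigr).
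\end{equation}
In particular, $\iota$ carries $\Omega\subset G(\mathbb{Z}[u^{\pm1}])$
to $\Omega\subset G(K)$.

We use the standard charts of $Y$, which are given by products of
root subgroups and Weyl elements.
Once the earlier coordinates are lifted to $W(R^+)$,
a point of $Y\langle\Lambda\rangle$ determines its next coordinate in
$R^{\sharp+}$. This has two consequences.
\begin{itemize}
\item[(a)] The map $Y(W(R^+))\to Y\langle\Lambda\rangle$ induced by
$W(R^+)[[\xi]]\to\Lambda$ is surjective.
If two points of the target are congruent modulo $[z^j]$,
then any lift of one is congruent modulo $[z^j]$ to a lift of the other.
\item[(b)] Locally on its target, $\mathrm{red}$ is an iterated fibration
in closed discs.
Hence it is \emph{acyclic}: after any base change, pullback along it
preserves cohomology with coefficients in $\ell$-power torsion local systems.
\end{itemize}
The map $\bT_Y\to Y^\circ(\cO^+/z)$ is acyclic for the same reason.
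Since $1/h<1$, the sheaf $\cL_\psi(z^{-1/h}f)$ is defined already on
the v-sheaf $Y^\circ(\cO^+/z)$.

\subsubsection*{Definition of $\Sigma_Y$, $\bX_Y$ and $\cL$}
Suppose that $Y$ maps to the component $e$.
We take $b,b'\in\Omega$ with $be=b'$.
A point $y\in Y^{\dR}$ defines a modification of $\cE_b$.
An isomorphism from $\cE_{b'}$ to this modification is an element
$g\in G(B_{[r_0,qr_0]}[1/\xi])$ such that
\[
 b\varphi(g)=gb' \ \text{ in } G(B_{r_0}),\qquad gG(B_{\dR}^+)=\mathrm m(y).
\]
Let $\Sigma_Y$ be the space of such pairs $(y,g)$ with
$y\in\bU_Y$ and $g\in\mathbb{I}_{r_0}$.
The group $I_b$ acts on it from the left, $I_{b'}$ acts from the right,
and $\Omega$ acts by conjugation.
Since $b,b'\in G(K)$, the Galois action on $F$ induces an action of $W_K$,
which we call the natural action.
We put $\bX_Y=\Sigma_Y/I_{b'}^+$.
Let $\cL$ be the local system on $\bX_Y$ associated to $\psi\circ\lambda$.
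We also consider the $T_b$-torsor
\[
 \widetilde Y^\circ=\{(y,t)\in Y_k^\circ\times T\mid
 \theta(y)=\varphi_b(t)t^{-1}\}\longrightarrow Y_k^\circ .
\]

\begin{prop}\label{redprop}
The map $\Sigma_Y\to\bU_Y$ is an $I_{b'}$-torsor.
There is an acyclic map $\bX_Y\to\widetilde Y^\circ(\cO^+/z)$
along which $\cL_\psi(z^{-1/h}f)$ pulls back to $\cL$.
It induces an isomorphism
\[
 \RGc(\bX_Y,\cL)^{T_b}\simeq N_Y
\]
that is compatible with $\Omega$ and the natural action of $W_K$.
\end{prop}
\begin{proof}
First, we construct points of $\Sigma_Y$.
Let $\tilde y\in Y^\circ(W(R^+))$.
In this proof, we write $A$ and $A^-$ for
$\iota(A(\tilde y))$ and $\iota(A^-(\tilde y))$.
By \eqref{iota}, we have $A\in\mathbb{I}_r$ for $r<1$.
For $r>1$, we have $A=A^-e$ and $A^-\in G_r^{\geq(r-1)/h}$.
Hence the product
\[
 g_-=\cdots\varphi_b^2(A^-)\,\varphi_b(A^-)
\]
converges in $G_r^{>0}$ for $r>1/q$, and $\varphi_b(g_-A^-)=g_-$.

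The element $A$ lies in $I(W(R))$, and its Teichm\"uller coordinates of
degree $j$ lie in $z^{-j/h}R^+$.
We solve Lang's equation
\begin{equation}\label{Langeq}
 \varphi_{b'}(g_+)=Ag_+,\qquad g_+\in I(W(R))
\end{equation}
degree by degree.
In degree $j>0$, it has the form $\varphi_{b'}(c)-c=c_0$,
where the coordinates of $c_0$ are in $z^{-j/h}R^+$.
So the coordinates of $c$ are in $z^{-j/(qh)}R^+$.
Thus $g_+\in\mathbb{I}_r$ for $r<q$.
Now
\begin{equation}\label{g}
 g=g_-Ag_+
\end{equation}
lies in $\mathbb{I}_{r_0}$ and satisfies
$b\varphi(g)=\varphi_b(g_-A^-)\varphi_{b'}(g_+)b'=gb'$.
It lies over the point $y=g_-d^{-1}\tilde y$.

Next, we show that every $y\in\bU_Y$ arises in this way.
By \eqref{iota}, the element $\iota^{-1}(g_-)$ lies in $G(\Lambda)$,
and is congruent to $1$ modulo $[z^{(q-1)/h}]$.
If $\tilde y$ changes by a multiple of $[z^j]$, then $\iota^{-1}(g_-)$ changes by
a multiple of $[z^{qj}]$.
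We start with a lift $\tilde y_0$ of $dy$, and let $\tilde y_{i+1}$ be a lift of
$d\,g_-(\tilde y_i)^{-1}y$.
By (a), we can choose these lifts so that they converge $[z]$-adically.
The limit gives $y$.
Since $J_{b'}\cap\mathbb{I}_{r_0}=I_{b'}$, the first claim follows,
and every point of $\Sigma_Y$ over $y$ has the form \eqref{g}.

Let $y'\in Y^\circ(R^+/z)$ be the reduction of $\tilde y$.
Modulo $[z]$, the element $\iota^{-1}(g_-)$ is a Laurent polynomial in $u$
whose coefficients are regular functions of $y'$.
So $\mathrm{red}(y)=\Phi(y')$ for an endomorphism $\Phi$ of the smooth scheme
$Y^\circ_{\cO_F/z}$.
It is the identity modulo a nilpotent ideal, and hence is an automorphism.
Therefore $y\mapsto y'$ is well defined and acyclic.

We write the image of $g_+$ in $T\ltimes E$ as $tc$, with
$t\in T(R^+)$ and $c\in E(R)$.
We put $s=\varphi_{b'}(t)$, $y''=s^{-1}y'$ and $w=\lambda(c)$.
By \eqref{Langeq} and \eqref{torus}, we have
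\begin{equation}\label{AS}
 \theta(y')=\varphi_{b'}(t)t^{-1},\qquad w^q-w\equiv z^{-1/h}f(y''),
\end{equation}
where the congruence is modulo topologically nilpotent elements.
The group $I_{b'}^+$ translates $w$ through $\lambda$.

We check that $t$ and $w$ depend only on $(y,g)$,
up to topologically nilpotent elements.
Two choices of $\tilde y$ have the same reduction $y'$.
So the coefficients of the two elements $A^-(\tilde y)$ are
congruent modulo $(\varpi,[z])$.
Take $1<r<q$. Since $1>1/h$, the two elements $g_-A^-$ agree modulo $G_r^{>1/h}$.
By \eqref{g}, the same holds for $g_+$.
Hence $tc$ is multiplied on the right by some $t_1c_1$ with
$v(t_1-1)>1/(rh)$ and $v(c_1)>0$.
Since $v(c)\geq-1/(qh)$, this changes $c$ by a topologically nilpotent element.

It follows that $\bX_Y$ is the pullback along $y\mapsto y'$ of the
$T_{b'}$-torsor given by the first equation in \eqref{AS}.
By \eqref{torus}, that equation is equivalent to
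$\theta(y'')=\varphi_b(t)t^{-1}$.
So $(y,g)\mapsto(y'',t)$ is an acyclic map to $\widetilde Y^\circ(\cO^+/z)$,
and $w$ identifies $\cL$ with the pullback of $\cL_\psi(z^{-1/h}f)$.

It remains to follow the group actions.
An element $\tau\in T_b$ replaces $\tilde y$ by $\tau\tilde y$ and
$g_+$ by $(e^{-1}\tau e)g_+$.
It fixes $y''$ and $w$, so $T_b$ acts through the deck transformations of
$\widetilde Y^\circ$.
An element of $\Omega$ conjugates each factor of \eqref{g}.
It translates $y''$ and fixes $w$.
An element of $W_K$ transforms the construction for $z^{1/h}$ into that for
$\zeta z^{1/h}$, where $\zeta^h\equiv1\bmod z$.
This multiplies $u$ by $[\zeta]^{-h}$, which is $1$ modulo $(\varpi,[z])$,
and translates $y'$ by $\rho^\vee(\zeta)$.
So $g_-A^-$ is again unchanged modulo $G_r^{>1/h}$, and $t$ and $w$ are unchanged.
Thus $y''$ is translated by $\rho^\vee(\zeta)$,
as in the definition of the action on $\bT_Y$.

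Comparing $\bX_Y$ and $\bT_Y$ with their common reduction,
we obtain an equivariant isomorphism
$R\Gamma(\bX_Y,\cL^{-1})^{T_b}\simeq R\Gamma(\bT_Y,\cL_\psi(-z^{-1/h}f))$.
Both spaces are cohomologically smooth of dimension $\dim Y$.
The last claim follows by Poincar\'e duality.
\end{proof}

\begin{prop}\label{left}
We have an isomorphism
\[
 \RGc(\bX_Y,\cL)\simeq
 \Ind_{\Omega\ltimes I_b^+}^{\Omega\ltimes I_b}
 \bigl(\kappa_e\otimes(\psi\circ\lambda)\bigr)\otimes N_Y .
\]
\end{prop}
\begin{proof}
It suffices to show that only the $T_b$-conjugates of $\psi\circ\lambda$
occur in the restriction to $I_b^+$.
Indeed, $T_b$ permutes these conjugates simply transitively.
So averaging identifies the $(\psi\circ\lambda)$-eigenspace with the
$T_b$-invariants, and we can apply Propositions \ref{tubep} and \ref{redprop}.

Let $\mathbf G$ be the group sheaf $I^+(W(\cO^+))$.
By \eqref{iota}, it preserves $\bU_Y$.
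The map $\gamma\mapsto\delta=\varphi_b(\gamma)^{-1}\gamma$ identifies
$I_b^+\backslash\mathbf G$ with $\mathbf G$.
Let $(y,g)\in\Sigma_Y$, and write $g\in[s]G_{r_0}^{>0}$ with $s\in T(R^+)$.
For $\gamma\in\mathbf G$, an element $\gamma gx$ defines an isomorphism
over $\gamma y$ if
\[
 \varphi_{b'}(x)=(g^{-1}\delta g)\,x,\qquad x\in G(B_{[r_0,qr_0]}).
\]
Since $\delta\in G_{r_0}^{\geq1/h}$, we have
$g^{-1}\delta g\equiv[s]^{-1}\delta[s]$ modulo $G_{r_0}^{>1/h}$.
Let $x_0\in\mathbf G$ be a solution of the equation for $[s]^{-1}\delta[s]$.
By Lemma \ref{Lang}, there is a solution $x$ that is congruent to $x_0$
modulo $G_{r_0}^{>1/h}$, and it is unique up to $I_{b'}^{++}$.
The class of $\gamma gx$ in $\bX_Y$ is characterized by
$\gamma gx\in gG_{r_0}^{>0}$.
So the action of $I_b^+$ on $\bX_Y$ extends to $\mathbf G$.
Further, the pullback of $\cL$ along the orbit map is
$\cL_\psi(\lambda_s(\delta))$, where $\lambda_s=\lambda\circ\Ad(s^{-1})$.
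This identification is $I_b^+$-equivariant,
because the equation for $x$ depends only on $\delta$.

We compute the isotypic parts of $R\Gamma(\bX_Y,\cL^{-1})$ by pushing forward along
\[
 [I_b^+\backslash\bX_Y]\longrightarrow[\mathbf G\backslash\bX_Y].
\]
This map is quasi-compact and quasi-separated.
So we can test vanishing on its geometric fibers
(\cite[Proposition 17.6]{Sch17}), that is, on
$R\Gamma(\mathbf G,\cL_\psi(-\lambda_s(\delta)))$.
The kernel of $\mathbf G\to E(\cO^+)$ is a limit of closed polydiscs.
Hence we may replace $\mathbf G$ by $E(\cO^+)$, and $I_b^{++}$ acts trivially.
A character of $I_b^+/I_b^{++}$ has the form $\psi\circ\lambda'$,
where $\lambda'$ is a linear form on $E$ with
$\lambda'\circ\varphi_b=\varphi\circ\lambda'$.
The eigenspace of the inverse of this character is
\[
 R\Gamma\bigl(E(\cO^+),\cL_\psi(\lambda'-\lambda_s)\bigr).
\]
If $\lambda'$ is not in the $T$-orbit of $\lambda$, then a coefficient of
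$\lambda'-\lambda_s$ is a unit, and this complex vanishes.
If $\lambda'=\lambda\circ\Ad(\tau^{-1})$, then $\tau\in T_b$,
because the stabilizer of $\lambda$ is trivial.
We conclude by Poincar\'e duality.
\end{proof}

\section{Realization of correspondence}\label{secReal}
We keep $Y$, $b$ and $b'$, and fix a character $\omega$ of $\Omega$.
The sheaf $\pi_{b',\omega}$ is the direct image with compact supports of a character
along the \'etale map $[*/(\Omega\ltimes I_{b'}^+)]\to\Bun_G$.
We pull back the correspondence defining $T_Y$ along this map on one side,
and along $[*/(\Omega\ltimes I_b)]\to\Bun_G$ on the other side.
By Proposition \ref{redprop}, the result contains
$[(\Omega\ltimes I_b)\backslash\bX_Y]$ as an open substack.
Extension by zero and Proposition \ref{left} give a map
\[
 c_Y\colon\ \pi_{b,\omega\kappa_e}\otimes N_Y\simeq
 \cInd_{\Omega\ltimes I_b}^{J_b}\bigl(\omega\otimes\RGc(\bX_Y,\cL)\bigr)
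 \longrightarrow T_Y(\pi_{b',\omega}).
\]

\subsubsection*{Definition of $\eta$}
Let $\eta$ be the unramified character of $W_K$ that sends an
arithmetic Frobenius element to $\kappa_e(b)\omega(e)^{-1}$.

Suppose that $\sigma\in W_K$ induces $\varphi^m$ on $k^{\mathrm{ac}}$.
Its action in \cite{FS} is $k^{\mathrm{ac}}$-linear.
Up to the absolute Frobenius, which acts trivially on cohomology,
it is the natural action followed by
\[
 g\mapsto\varphi^{-m}(g)=b^mg\,b'^{-m}=(b^mg\,b^{-m})e^{-m}.
\]
This map acts on the $(\psi\circ\lambda)$-eigenspace by $\eta(\sigma)$.
Hence $c_Y$ is $W_K$-equivariant if we replace $N_Y$ by $N_Y\otimes\eta$.

\begin{prop}\label{split}
The map $c_Y$ has a section as a map of sheaves on $\Bun_G$.
\end{prop}
\begin{proof}
We put $\pi=\pi_{b',\omega}$.
Let $Y'$ be the Bott--Samelson variety obtained by reversing the chains of
modifications, and put $Y''=Y'*Y$.
Up to a shift and a twist, which we omit, $\cK_{Y'}$ is dual to $\cK_Y$
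for convolution (\cite[VI.8]{FS}).
So $T_{Y'}$ is right adjoint to $T_Y$. The unit
\[
 \pi\longrightarrow T_{Y'}T_Y(\pi)=T_{Y''}(\pi)
\]
is induced by a map of kernels $\cS_1\to\cK_{Y''}$,
where $\cS_1$ is supported at the base point of $\Gr^{\dR}$.
It suffices to show that the unit factors through $T_{Y'}(c_Y)$,
since the adjoint of such a factorization is a section of $c_Y$.

First, we show that the unit factors through $c_{Y''}$.
The fiber of $Y''^{\dR}$ over the base point lies in $\bU_{Y''}$,
because $\Lambda[1/\xi]\cap B_{\dR}^+=\Lambda$.
Let $O$ be the set of points in the image of $\mathrm m$ whose fibers lie in
$\bU_{Y''}$.
Since $\mathrm m$ is proper, $O$ is an open neighbourhood of the base point
in this image, and it is stable under $\Omega\ltimes I_{b'}$.
The condition $g\in\mathbb{I}_{r_0}$ involves only $g$,
so $\Sigma_{Y''}$ descends to $O$.
Therefore, we can carry out the construction of $c_{Y''}$ over $O$,
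functorially in the kernel.
For $\cS_1$, it gives the identity of $\pi$.
For $\cK_{Y''}$, it gives a map that factors through $c_{Y''}$.

Next, we show that $c_{Y''}$ factors through $T_{Y'}(c_Y)$.
Let $\bX'\subset\bX_{Y''}$ be the open subspace over $(Y'')^{\circ\circ}$.
The open subset $(Y'')^{\circ\circ}$ is $T$-stable,
and the acyclic map of Proposition \ref{redprop} can be restricted to it.
So Proposition \ref{tubep} gives
\[
 \RGc(\bX',\cL)\xrightarrow{\ \sim\ }\RGc(\bX_{Y''},\cL).
\]
A point of $\bX'$ lies over a point $y_1\in\bU_{Y'}$.
Take $(y_1,g_1)\in\Sigma_{Y'}$, where the roles of $b$ and $b'$ are exchanged.
Then $g_1$ identifies $Y^{\dR}$ with the fiber of $Y''^{\dR}$ over $y_1$.
In the factorization \eqref{g} of $g_1$, the elements $\iota^{-1}(g_\pm)$
lie in $G(\Lambda)$, and lie in $T$ modulo a positive power of $[z]$.
Since $\Gr^\circ$ is a $T$-stable group,
$g_1$ identifies $\bU_Y$ with the fiber of $\bU_{Y''}$.
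Since $\mathbb{I}_{r_0}$ is a group, $(g_1,g_2)\mapsto g_1g_2$ gives an isomorphism
\[
 \Sigma_{Y'}\times^{I_b}\bX_Y\simeq\bX' .
\]
The left hand side is open in the space whose compactly supported cohomology
is the stalk at $\cE_{b'}$ of $T_{Y'}$ applied to the source of $c_Y$.
All the maps are extensions by zero and traces for \'etale maps,
and they are $(\Omega\ltimes I_{b'})$-equivariant.
This gives the required factorization.
\end{proof}

\section{Local Langlands correspondence}\label{secLLC}
Propositions \ref{tubep} and \ref{split} bound the Hecke translates from above.
The next lemma shows that such a bound is attained
and determines the parameter.

\begin{lem}\label{growth}
Let $V$ be a representation of $\widehat G$.
Let $(\pi_i)_{i\in\mathbb{Z}/N\mathbb{Z}}$ be representations of the form
$\pi_{b,\omega}$.
Assume that $T_V(\pi_i)\simeq\pi_{i+1}\otimes M_i$,
where $M_i$ is a graded vector space of total dimension at most $\dim V$.
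Then $M_i^{\mathrm{ss}}\simeq V\circ\phi_{\pi_0}$ as representations of $W_K$
for all $i$.
\end{lem}
\begin{proof}
We have $R\mathrm{Hom}(\pi_i,\pi_i)=\Ql$, so $W_K$ acts on $M_i$.
The group $W_K^m\rtimes\mathfrak S_m$ acts on the multiplicity space in
\[
 T_{V^{\otimes m}}(\pi_0)\simeq\pi_m\otimes M_{m-1}\otimes\dots\otimes M_0,
\]
and $W_K^m$ acts factor by factor.

Let $U$ be an irreducible representation of $W_K$.
Let $n_U$ and $n_{U,i}$ be the dimensions of the $U$-isotypic parts of
$V\circ\phi_{\pi_0}$ and $M_i^{\mathrm{ss}}$.
By lifting idempotents, we find $P\in\Ql[W_K]$ that acts on
$V$ and $M_i$ as idempotents of ranks $n_U$ and $n_{U,i}$.
The operator $P^{\otimes m}$ commutes with $\mathfrak S_m$.

Assume that $n_U>0$.
By Schur--Weyl duality, the length of $(PV)^{\otimes m}$ as a representation of
$\mathfrak S_m$ is at most $(m+1)^{n_U^2}$.
So it has an irreducible constituent $\chi$ with
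$\dim\chi\geq n_U^m/(m+1)^{n_U^2}$.
Let $P_\chi$ be the central idempotent of $\chi$.
We form the partial trace of $P_\chi P^{\otimes m}$ on $T_{V^{\otimes m}}(\pi_0)$,
using the unit and the counit of $V^{\otimes m}$.
It is a linear combination of the operators \eqref{exc}.
Hence it equals the trace of $P_\chi P^{\otimes m}$ on $V^{\otimes m}$,
which is not zero.
So $\chi$ occurs in $PM_{m-1}\otimes\dots\otimes PM_0$.
Letting $m\to\infty$, we obtain
\[
 n_U\leq\Bigl(\prod_i n_{U,i}\Bigr)^{1/N}\leq\frac1N\sum_i n_{U,i}.
\]
This holds trivially if $n_U=0$.
When we sum over $U$, the left hand side gives $\dim V$,
and the right hand side gives at most $\dim V$.
So all these inequalities are equalities, and $n_{U,i}=n_U$ for all $i$.
\end{proof}

\begin{thm}\label{main}
Let $G$ be a split simple adjoint group over a non-archimedean local field $K$.
Let $V$ be an irreducible representation of $\widehat G$,
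and let $e\in\Omega$ be the component supporting $\cS_V$.
Take $b'\in\Omega$ and a character $\omega$ of $\Omega$.
We put $b=b'e^{-1}$ and $\pi=\pi_{b',\omega}$.
Then $\Kl_V$ is constant on $\Delta$, and we have a $W_K$-equivariant isomorphism
\[
 T_V(\pi)\simeq\pi_{b,\omega\kappa_e}\otimes M_V,
\]
where $M_V$ is a representation of $W_K$ placed in degree zero. Moreover,
\[
 M_V^{\mathrm{ss}}\simeq V\circ\phi_\pi\simeq(\Kl_{V,K}\otimes\eta)^{\mathrm{ss}}.
\]
\end{thm}
\begin{proof}
Let $Y$ be any Bott--Samelson variety over the component $e$.
By Lemma \ref{dec} and Propositions \ref{tubep} and \ref{split}, we have
$T_{V_Y}(\pi_{b',\omega})\simeq\pi_{b,\omega\kappa_e}\otimes M$
for a graded vector space $M$ with
\[
 \dim M\leq\dim H^*(N_Y)\leq\dim V_Y .
\]
This holds for all $(b',\omega)$, and
$(b',\omega)\mapsto(b'e^{-1},\omega\kappa_e)$ is a permutation of a finite set.
So Lemma \ref{growth} applies, and both inequalities are equalities.
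Therefore $c_Y$ and \eqref{toKl} are isomorphisms.
The map \eqref{toKl} is the stalk of a map of lisse complexes on the
connected space $\Delta$, whose source is constant.
Hence each $\Kl_{V_j}$ is constant on $\Delta$,
and $H^j(N_Y)$ has the same semisimplification as $\Kl_{V_j,K}(-j/2)$.

We take $Y$ such that $V$ occurs in $V_Y$ and
all the other constituents have smaller highest weights.
For each constituent $V'$, the sheaf $T_{V'}(\pi)$ is a direct summand of
a shift of $T_Y(\pi)$.
So it is $\pi_{b,\omega\kappa_e}\otimes M_{V'}$ for a graded representation
$M_{V'}$ of $W_K$.
By Lemma \ref{dec} and the equivariance of $c_Y$, we have
\[
 \sum_j\bigl[M_{V_j}(-j/2)[-j]\bigr]
 =\sum_j\bigl[(\Kl_{V_j,K}\otimes\eta)(-j/2)[-j]\bigr]
\]
in the Grothendieck group of graded representations of $W_K$.
By induction on the highest weight, we may cancel the terms that come from
constituents other than $V$.
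If $[M_V]-[\Kl_{V,K}\otimes\eta]$ were not zero,
its part of top degree would survive in the remaining sum.
So $M_V$ lies in degree zero and has the same semisimplification as
$\Kl_{V,K}\otimes\eta$.
In particular, $\dim M_V=\dim V$ for all $(b',\omega)$.
Applying Lemma \ref{growth} to $V$, we obtain
$M_V^{\mathrm{ss}}\simeq V\circ\phi_\pi$.
\end{proof}

\begin{cor}\label{GR}
Let $\pi$ be a simple supercuspidal representation of $G(K)$.
Then $\Ad\circ\phi_\pi$ has no inertia invariants, and its Swan conductor is $n$.
Thus $\phi_\pi$ is a simple wild parameter.
\end{cor}
\begin{proof}
For the adjoint representation, we have $e=1$ and $\eta=1$.
The local monodromy of $\Kl_{\Ad}$ at $x=0$ has the two stated properties.
This is \cite[Theorem 2]{HNY13}, whose restriction on $p$ for
groups that are not simply laced is removed in \cite[\S4.5]{XZ22}.
Both properties are preserved by \eqref{Del} and by semisimplification.
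So the claim follows from Theorem \ref{main}.
\end{proof}

\begin{rem}
If $V$ is minuscule, the shtuka spaces form a tower of rigid analytic varieties.
Theorem \ref{main} says that the $\pi$-part of its cohomology lies in the
middle degree, and computes that part.

Let $G=\mathit{PGL}_2$ and let $V$ be the standard representation.
The tower is the Lubin--Tate tower modulo the center.
The support of $\cS_V$ meets $\Gr^\circ$ in $\mathbb{G}_m$, on which $f=y+y^{-1}$.
The group $\Omega$ acts by $y\mapsto y^{-1}$.
The character $\kappa_e$ is non-trivial,
because $\cL_\psi(f)$ has no cohomology on the quotient line.
If $p=2$, then $q-1$ is odd, so every supercuspidal representation of
conductor three is a twist of some $\pi_{1,\omega}$.
Hence we recover \cite[Theorem 5.3]{IT12}, with the primitive representation
of $W_K$ expressed by the Kloosterman sheaf.
\end{rem}

\end{document}
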